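# Zipping Core-Sparse Planar Metrics

Claude

*Autonomous unpublished manuscript*

## Exact Dynamic Distances in $n^{1/2+o(1)}$ Time

**Abstract.** A *dynamic distance oracle* reports shortest-path distances in a graph undergoing edge insertions and deletions. For planar graphs, the best published online bound for exact distances is $\tilde O(n^{2/3})$ time per operation, and it goes back to Fakcharoenphol and Rao [FOCS 2001]. Das, Probst Gutenberg, and Wulff-Nilsen [SODA 2022] reached $\tilde O(\sqrt n)$ for offline and for incremental updates, and they asked about the online, fully dynamic case.

In this work, we achieve $n^{1/2+o(1)}$ amortized time per operation for unweighted undirected plane graphs, with no restriction on degrees or face sizes. Our starting point is the core-sparse Monge matrix multiplication of Gawrychowski, Gorbachev, and Kociumaka [arXiv, 2024]. A product describes paths that cross an interface once. We adapt their recursion to paths that cross it arbitrarily often, so that two planar metrics can be glued in time near-linear in their perimeters. Large faces prevent the usual separators from having small perimeter. We therefore glue along the paths of random low-diameter trees.

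## 1 Introduction

In the *dynamic planar distance problem*, an $n$-vertex planar graph undergoes edge insertions and deletions, interleaved with queries for the distance between two vertices. Fakcharoenphol and Rao [FR06] observed that distances along a face form Monge matrices, and they obtained $\tilde O(n^{2/3})$ time per operation. Later work [Kle05, KMNS17] reduced the logarithmic factors, but the exponent has not changed; see [KW26] for a recent account. To our knowledge, no better exponent has been published even for an unweighted undirected plane graph whose edges are switched on and off.

The natural target is $\sqrt n$, the size of a planar separator. Under the OMv conjecture, $n^{1/2-o(1)}$ time is necessary for weighted graphs and $n^{1/3-o(1)}$ for unweighted ones [AD16]. Das, Probst Gutenberg, and Wulff-Nilsen [DPW22] asked whether the target can be met when updates preserve the embedding. They met it for updates known in advance and for updates that only decrease weights. It has also been met for reachability in plane graphs [DS07] and surpassed for approximate undirected distances [FGPP24].

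The bottleneck in [FR06] is that a piece with $b$ boundary vertices has $b^2$ boundary distances. String algorithms avoid this cost. Tiskin [Tis15] multiplies implicit *unit-Monge* matrices in near-linear time. Russo [Rus12] and Gawrychowski, Gorbachev, and Kociumaka [GGK24] do the same for Monge matrices with a small *core*, that is, with few non-zero mixed second differences. This leads to fast dynamic algorithms on acyclic alignment grids [CKM20, GK25]. Abboud, Gawrychowski, Mozes, and Weimann [AGMW18] used the unit-Monge property to compress unweighted planar metrics, and they remarked that they could not exploit the fast product.

There are two obstacles. First, a shortest path may cross the interface between two pieces many times, so one needs a closure rather than a product. Second, the core need not be small when faces are large: the distances among $m^{1/3}$ vertices on a face of an unweighted $m$-vertex planar graph may require $\Omega(m^{2/3})$ bits [GPPR04].

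**Our Results.** We overcome both obstacles in the fixed-embedding model, where each inserted edge is drawn inside a face.

**Theorem 1.1.** *There is a randomized data structure that preprocesses an unweighted undirected $n$-vertex plane graph in $n^{1+o(1)}$ time and then supports online edge insertions, edge deletions, and exact distance queries in $n^{1/2+o(1)}$ amortized time each. Over polynomially many operations, all answers are correct with high probability, even if the operations depend on earlier answers.*

The same bound holds for a fixed plane graph whose edge lengths change within $\{1,\dots,W,\infty\}$ for $W=n^{o(1)}$. It suffices to replace each edge by $W$ parallel paths and keep at most one of them intact.

Our main tool concerns *circular metrics*, which abstract the distances along one face (Definition 2.1). The *width* of such a metric (Definition 3.2) is at most its number of points plus its perimeter.

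**Theorem 1.2 (Zipping).** *Let $V$ be a circular metric with consecutive points $s_k,\dots,s_1,s'_1,\dots,s'_k$, called the* seam*, such that each $V(s_i,s'_i)$ is an integer. Let $\lambda$ be the sum of the $2k-1$ distances between consecutive seam points. Identify $s_i$ with $s_i'$ for every $i$, and discard all seam points except $s_k=s'_k$. The resulting metric is circular, and its core can be computed from the core of $V$ in $\tilde O(\operatorname{width}(V)+\lambda)$ time.*

The proof follows the scheme of [GGK24]: compress the instance to the size of its core, halve the interface, recurse, and decompress. What is new is a compression step that remains valid under closure.

The data structure also draws on top trees [AHLT05], low-stretch trees [AKPW95], $j$-trees and dynamic tree embeddings [Mad10, CGHPS20, FGH21], Frederickson's clustering [Fre85], and ball growing [LR99].

**Open Problems.** We do not resolve the question of [DPW22] for directed graphs or large weights, and we do not handle insertions that force a new embedding. For unit weights, the optimal exponent remains open between $1/3$ and $1/2$.

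## 2 Preliminaries

The notation $\tilde O$ hides factors polylogarithmic in $n$, and $\hat O$ hides factors $n^{o(1)}$. All numbers fit in $O(\log n)$-bit words.

A *plane graph* is a simple graph drawn on the sphere without crossings. Each edge has two *darts*, one at each endpoint. The cyclic order of the darts at a vertex is its *rotation*. An insertion specifies the positions of the new darts. We assume that the faces of the current drawing can be listed in $\tilde O(n)$ time. This is automatic for connected graphs and for subgraphs of a fixed plane graph. In general, it means that the drawing records which components lie in which faces.

Our auxiliary graphs also have *stubs*. A stub is an infinitesimally short half-edge, so it has a position in one rotation and lies in one face. Distances between stubs are the distances between their vertices.

**Definition 2.1.** Consider $N$ points in cyclic order, with $N$ *gaps* between consecutive points. Any two gaps define a *cut*, which splits the points into two intervals. A *circular metric* $V$ assigns a weight from $\frac12\mathbb Z_{\ge0}$ to each cut, and $V(x,y)$ is the total weight of the cuts separating $x$ from $y$. The *core* of $V$ is the list of cuts with non-zero weights, and $\delta(V)$ is its size. The *length* of a gap is the distance between its two points. The *perimeter* is the total length of all gaps.

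These are the half-integral circular decomposable, or Kalmanson, metrics [CF98]. Distinct points may be at distance zero.

**Definition 2.2.** An *emulator* is a collection of circular metrics whose points are labeled by vertices and whose entries can be accessed in $\tilde O(1)$ time. Its *size* is the total number of points. We view it as a graph with one weighted clique per metric. It is *sound* for a graph $P$ if no entry is smaller than the corresponding distance in $P$.

We use four known results.

**Fact 2.3 (FR-Dijkstra [FR06, KMNS17]).** *The distance between two vertices of an emulator of size $N$ can be computed in $\tilde O(N)$ time.*

This algorithm needs only entry access and the Monge property between disjoint intervals of points, which follows from (1) below.

**Fact 2.4 ([Mil86], applied to a triangulation).** *Given a plane graph with $N$ vertices, one can find in $\tilde O(N)$ time a Jordan curve that meets the graph only in $O(\sqrt N)$ vertices and has at most $2N/3$ vertices strictly on each side.*

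**Fact 2.5 ([MPX13]).** *Given an unweighted multigraph of size $M=O(n)$ and $p\in[1/n,1/2]$, one can sample in $\tilde O(M)$ time a subforest with trees of depth $O(p^{-1}\log n)$ such that each edge joins different trees with probability at most $p$.*

**Fact 2.6 ([KMP24, Theorem 1.2]).** *For a graph of size $O(m)$ undergoing polynomially many edge insertions and deletions, there is a deterministic data structure with $m^{1+o(1)}$ preprocessing time and $m^{o(1)}$ time per operation that returns estimates between $\operatorname{dist}(x,y)$ and $\gamma\cdot\operatorname{dist}(x,y)$, where $\gamma=m^{o(1)}$.*

## 3 Properties of Circular Metrics

Number the points $1,\dots,N$, read $N+1$ as $1$, and name each cut by its side $[a,b]\subseteq[2,N]$. The weight of this cut satisfies
$$2w_{[a,b]}=V(a-1,b)+V(a,b+1)-V(a,b)-V(a-1,b+1).\tag{1}$$
Indeed, a unit-weight cut with indicator vector $\chi$ contributes $2(\chi_a-\chi_{a-1})(\chi_b-\chi_{b+1})$ to the right-hand side. Thus, up to scaling, our core is the core of [GGK24]. Moreover, the $\binom N2$ cuts form a basis of the symmetric matrices with zero diagonal. Such a matrix is therefore a circular metric exactly when all right-hand sides of (1) are non-negative integers.

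We first convert between cores and entries, by range sums as in [GK25] and by binary search as in [Rus12].

**Lemma 3.1.** *In $\tilde O(N+\delta(V))$ time, the core of $V$ can be preprocessed for $\tilde O(1)$-time entry access. Conversely, given such access, the core can be computed in $\tilde O(N+\delta(V))$ time.*

*Proof.* For $a\le b$, let $g(a,b)=\frac12(V(1,a)+V(1,b)-V(a,b))$. This is the total weight of the intervals containing $[a,b]$, which is a two-dimensional range sum over the core. We have $V(a,b)=g(a,a)+g(b,b)-2g(a,b)$.

Conversely, $g(a,b)-g(a-1,b)=\sum_{b'\ge b}w_{[a,b']}$ is non-increasing in $b$. For each $a$, we find its jumps by binary search. ∎

**Definition 3.2.** The *width* of $V$ is the minimum over $c\ge 0$ of $N+c^2+\mu_c$, where $\mu_c$ is the total length of all but the $c$ longest gaps.

**Observation 3.3.** *We have $\delta(V)\le2\operatorname{width}(V)$. Neither deleting points nor decreasing distances increases the width.*

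*Proof.* The length of a gap is the total weight of the cuts using it. Hence, at most $2\mu_c$ core cuts use a gap outside the $c$ longest, and at most $c^2$ cuts do not. Deleting a point merges two gaps into one whose length is at most the sum of theirs. ∎

*Identifying* two points means linking them at cost zero and taking shortest-path distances.

**Lemma 3.4.** *The following operations produce circular metrics.*

1. *Deleting points.*
2. *Joining $V_1$ and $V_2$ at points $x_1$ and $x_2$. Here, the cycle of $V_2$ is opened next to $x_2$ and inserted next to $x_1$, so that $x_1$ and $x_2$ become consecutive. Points $y_1$ of $V_1$ and $y_2$ of $V_2$ get distance $V_1(y_1,x_1)+V_2(x_2,y_2)$.*
3. *Identifying consecutive points $s,s'$ at integer distance. This changes every distance by an integer.*

*The first two operations take time near-linear in the input widths.*

*Proof.* In the first two cases, every cut remains a cut or disappears. In a join, the points of one metric follow the joining point of the other.

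In the third case, note that $V(x,y)\equiv V(1,x)+V(1,y)\pmod 1$. Hence $V(x,s)+V(s',y)\equiv V(x,y)\pmod 1$, so distances change by integers, and the right-hand side of (1) stays integral.

For non-negativity, place the points on a circle and draw the core cuts as straight chords in general position. Take the dual graph of the arrangement inside the disc. Give each dual edge the weight of its chord, and attach each point to its cell by a zero-length edge. This plane graph realizes $V$: a path between two points crosses every chord separating them, and the straight segment crosses just those chords, once each.

After we add a zero-length edge $ss'$, all points are still on the outer face. Shortest paths from $a-1$ to $b$ and from $a$ to $b+1$ therefore meet. Re-pairing them at a common vertex shows that the right-hand side of (1) is non-negative. ∎

## 4 Core-Sparse Zipping Algorithm

*Proof of Theorem 1.2.* Denote the output by $\bar V$. It arises by identifying $s_1$ with $s_1'$, deleting both, identifying $s_2$ with $s_2'$, and so on. By Lemma 3.4 and Observation 3.3, it is circular and has width at most $\operatorname{width}(V)$. By Lemma 3.1, it suffices to provide fast access to its entries.

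If $k=1$, we use
$$\bar V(x,y)=\min\{V(x,y),\ V(x,s_1)+V(s_1',y),\ V(x,s_1')+V(s_1,y)\}.$$
Otherwise, we proceed in three steps.

*Compression.* Write $V=W+E$, where $W$ consists of the cuts that use one of the $2k-1$ seam gaps. These cuts have total weight at most $\lambda$, so $W$ has perimeter at most $2\lambda$ and at most $4\lambda$ non-zero gaps. From each maximal run of non-seam points at $W$-distance zero, we keep one representative. The compressed metric has width $O(k+\lambda)$ and agrees with $V$ on the seam.

*Recursion.* Let $j=\lceil k/2\rceil$. In the compressed metric, we recursively zip $s_j,\dots,s'_j$ and delete the surviving seam point. We then recursively zip $s_k,\dots,s_{j+1},s'_{j+1},\dots,s'_k$, which is allowed because distances have changed by integers. Through the representatives, this gives access to $\bar W$.

*Decompression.* No cut of $E$ separates two seam points. Hence, $e(x)=E(x,s)$ is the same for all seam points $s$. We claim that
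$$\bar V(x,y)=\min\{V(x,y),\ \bar W(x,y)+e(x)+e(y)\}.\tag{2}$$
By the triangle inequality, a shortest route after the identifications is either direct or has only seam points as intermediate stops. A route of the latter kind costs exactly $e(x)+e(y)$ more in $V$ than in $W$, however many stops it makes. The only additional candidate on the right of (2) is $W(x,y)+e(x)+e(y)$, and this is at least $W(x,y)+E(x,y)=V(x,y)$. This proves (2).

It remains to bound the running time. Let $\lambda_1$ and $\lambda_2$ be the seam lengths in the two recursive calls. After the first call, the distance between $s_{j+1}$ and $s'_{j+1}$ is at most $V(s_{j+1},s_j)+V(s'_j,s'_{j+1})$. Therefore $\lambda_1+\lambda_2\le\lambda$.

Excluding recursion, each call takes time near-linear in its input width. Below the root, that width is linear in the parameters $k+\lambda$ of the parent call. Each of the $O(\log k)$ lower levels thus costs $\tilde O(k+\lambda)$ in total. ∎

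## 5 Dynamic Distance Queries: Sketch

We rebuild the data structure every $\lceil\sqrt n\rceil$ operations. A recursive separator decomposition reduces a query to $O(\log n)$ regions. For each region, we need an emulator of size $\hat O(\sqrt n)$ that preserves the distances among $O(\sqrt n)$ stubs lying on few faces.

Consider first the paths of length $\hat O(\sqrt n)$. We maintain a random forest with trees of diameter $\hat O(\sqrt n)$ such that any fixed short path is likely to stay within one tree's vertex set. We split the tour around each tree hierarchically into *blocks*. A block meets other blocks only along at most two tree paths. These paths are short regardless of the face sizes, so Theorem 1.2 merges blocks in $\hat O(\sqrt n)$ time. A merge passes upward only the distances that involve these tree paths. Other distances between stubs stay where they were computed, which avoids ever storing the large core in one place.

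A single update may cut a tree and invalidate many edges at once. To handle this, each block also stores versions of itself without the edges between its two sides.

Long paths are cut into short ones using a low-diameter decomposition. Cutting all inter-cluster edges would scatter stubs over too many faces. We show that it suffices to cut those that lie in, or between, the faces holding the original stubs.

Appendix A develops the blocks, Appendix B handles short paths, and Appendix C completes the proof of Theorem 1.1.

## A Blocks and Their Summaries: Formal Proofs

**Definition A.1.** A *frame* of a plane graph $P$ with stubs consists of a forest $F\subseteq P$ on all vertices and a set of *live* edges. Every edge of $F$ is live, and every live edge has both endpoints in one tree. For a tree $A$ of $F$, let $P_A$ consist of $A$ with its live edges and stubs.

The darts and stubs of $P$ are called *letters*. A dart is a *step* if its edge is in $F$, a *bracket* if its edge is live but not in $F$, and a *blank* otherwise. A letter starts at its vertex. A step ends at the other endpoint of its edge, and any other letter ends where it starts.

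The *successor* of a step is the letter following the opposite dart in its rotation. The successor of any other letter is the next letter in its own rotation. The letters of a tree $A$ form one successor cycle, the *tour* around $A$. By planarity, the bracket pairs of a tour do not cross. Two positions of the tour lie in the same face of $P_A$ exactly when no bracket pair separates them.

An *arc* $w$ is a non-empty sequence of consecutive letters of a tour. It visits a subtree $T(w)$. Its *spine* $\operatorname{sp}(w)$ is the tree path from its start to its end.

**Observation A.2.** *If $w$ and $w'$ are disjoint arcs, then every common vertex of $T(w)$ and $T(w')$ lies on both spines. If $w'$ directly follows $w$, then $T(w)\cap T(w')$ is a suffix of $\operatorname{sp}(w)$ and, reversed, a prefix of $\operatorname{sp}(w')$. Cancelling it yields $\operatorname{sp}(ww')$.*

*Proof.* A vertex of $T(w)$ off the spine lies beyond an edge that $w$ traverses in both directions. The tour visits the subtree beyond this edge only between these two steps. For the second claim, the intersection is a connected part of both spines that contains the end of $w$. ∎

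**Definition A.3.** A *single block* is an arc that contains the partner of each of its brackets. A *double block* is a pair $(u,v)$ of disjoint arcs of a tour whose union has this property and which has at least one *rung*, that is, a bracket pair split between $u$ and $v$. We identify $(u,v)$ with $(v,u)$. An *atom* is a step, a blank, a stub, or a bracket pair. Blocks are combined by three operations:

- *attach* a single block at either end of an arc of another block;
- *nest* $(u_1,v_1)$ and $(u_2,v_2)$ into $(u_1u_2,v_2v_1)$;
- *close* $(u,v)$ into $uv$ when $v$ directly follows $u$.

A *parse tree* of a block describes how it is built from atoms by these operations.

**Lemma A.4.** *A block $Q$ whose arcs are partitioned into the arcs of $q$ blocks can be built from these blocks by $O(q)$ operations of depth $O(1+\log q)$. Given the order of the arcs, these operations can be found in $\tilde O(q)$ time.*

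*Proof.* Call the given blocks *items*. Double items do not cross, because their rungs do not.

Suppose that $Q$ is double. The items meeting both its arcs are nested. They alternate with *layers*, each consisting of at most two single blocks. Split this sequence at its median element, weighting elements by their numbers of items. Then $Q$ arises by $O(1)$ operations from items, single blocks, and double blocks with at most $q/2$ items.

Suppose that $Q$ is single. If some double item encloses more than $q/2$ items, take the innermost one. This item and everything outside it form a double block with at most $q/2$ items. We obtain $Q$ by attaching the inside and closing. The inside, or all of $Q$ if there is no such item, is a concatenation of single items and of double items with their contents. Each content has at most $q/2$ items. Split this concatenation at its weighted median. Then $Q$ arises by $O(1)$ operations from items and blocks with at most $q/2$ items.

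Recursing proves the lemma. ∎

We now attach a metric to each block $Q$. The graph $\Gamma(Q)$ consists of a separate copy of $T(w)$ for each arc $w$ of $Q$, together with the edges of the bracket pairs of $Q$ and the stubs of $Q$.

A stub is *hidden* in $Q$ if, within its arc, it lies between two partner brackets or between two rung brackets. Otherwise, it is *exposed*. A stub hidden in a block stays hidden in every block built from it.

The *boundary* of a single block $w$ is the cyclic sequence consisting of $\operatorname{sp}(w)$ followed by the exposed stubs in reverse order. The boundary of a double block $(u,v)$ is
$$u^<,\ \operatorname{sp}(u),\ u^>,\ v^<,\ \operatorname{sp}(v),\ v^>.$$
Here $w^<$ and $w^>$ list the exposed stubs of $w$ before its first rung and after its last rung, respectively, each in reverse order.

**Definition A.5.** A *table* of $Q$ is a circular metric on its boundary that is at least $\operatorname{dist}_{\Gamma(Q)}$, with equality whenever one of the two points is on a spine. A *summary* is a table given as a metric $S$, all of whose core cuts separate two spine points, plus *offsets*, which are weights on cuts that isolate a single stub.

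Assume that all trees have diameter at most $D$ and that there are at most $\kappa$ stubs. Let $\mu(Q)=\min\{|Q|,D+\kappa\}$, where $|Q|$ is the number of letters. The boundary has $O(\mu(Q))$ points.

The metric $S$ also has perimeter $O(\mu(Q))$. To see this, skip the stubs and consider cyclically consecutive spine points. Their distances sum to $O(\mu(Q))$, since $\Gamma(Q)$ has diameter at most $\min\{|Q|,2D+1\}$. Every core cut of $S$ separates one such pair.

**Lemma A.6.** *If $Q$ is obtained by one operation, then a table and a summary of $Q$ can be computed from the summaries of the operands in $\tilde O(\mu(Q))$ time. If this is done throughout a parse tree of $Q$, then, for any distinct exposed stubs $x,y$ of $Q$, the table of some node has the entry $\operatorname{dist}_{\Gamma(Q)}(x,y)$ for $x,y$.*

*Proof.* We only identify spine points, so we can set the offsets aside and restore them afterwards. By Observation A.2, $\Gamma(Q)$ arises from the graphs of the operands by identifying the cancelled parts of their spines. We perform the same identifications on the metrics.

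- To attach, join the metrics at the common end of the two arcs, so that the two spines are consecutive. Then zip the cancelled parts.
- To nest, delete $u_1^>,v_1^<,u_2^<,v_2^>$ and join at the end of $u_1$ and the start of $u_2$. The order becomes
$$u_1^<,\ \operatorname{sp}(u_1),\ \operatorname{sp}(u_2),\ u_2^>,\ v_2^<,\ \operatorname{sp}(v_2),\ \operatorname{sp}(v_1),\ v_1^>.$$
Then zip at both junctions.
- To close, delete $u^>,v^<$ and zip at the junction of $\operatorname{sp}(u)$ and $\operatorname{sp}(v)$.

In each case, the remaining points form the boundary of $Q$ in the required order. Distances between spine points are integers and all perimeters are $O(\mu(Q))$. Hence Theorem 1.2 applies and takes $\tilde O(\mu(Q))$ time.

The result is at least $\operatorname{dist}_{\Gamma(Q)}$. A shortest path that meets a spine of an operand splits into paths in the operands, each with an endpoint on a spine. The entry for its endpoints is thus exact. In particular, the result is a table. A shortest path that meets no such spine stays in one operand, and so do the stubs at its ends. The second claim follows by induction.

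To obtain a summary, remove each cut that has a side consisting only of stubs. Add its weight to the offset of every stub on that side, using prefix sums. This preserves all distances to spine points and decreases no distance. ∎

We next handle a tour whose stubs lie on two faces. This requires gluing a disc into a cylinder.

**Lemma A.7.** *Let $Q=(u,v)$ be a double block containing the entire tour of a tree $A$. From its summary, one can compute in $\tilde O(\mu(Q))$ time a circular metric that has $O(1)$ points per exposed stub and is sound for $P_A$. If two distinct exposed stubs have a shortest path in $P_A$ that meets $\operatorname{sp}(u)$, then some entry for them equals their distance.*

*Proof.* Let $\mu=\mu(Q)$, and set the offsets aside. The two spines are the same path, from $a$ to $b$ in $u$ and reversed in $v$. If $a=b$, we list this point twice on each spine. Identifying the two spines in $\Gamma(Q)$ gives $P_A$.

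Take copies of the summary indexed by $i\in\mathbb Z$. Identify $\operatorname{sp}(v)$ in copy $i$ with $\operatorname{sp}(u)$ in copy $i+1$, and let $d$ be the distance in this infinite strip. Write $x_i$ for the $i$-th copy of a stub $x$, and $a_i,b_i$ for the ends of $\operatorname{sp}(u)$ in copy $i$. With the offsets restored, $d$ is sound for $P_A$. A shortest path that meets the spine lifts to the strip. It thus suffices to represent $\min_i d(x_0,y_i)$ for all $x,y$.

Call the copies of $b,u^>,v^<$ *upper* points and the copies of $a,v^>,u^<$ *lower* points. Two finite strips are concatenated by joining them at $b$ and zipping the rest of their common spine. Hence, every finite strip is circular in the following order: left spine, upper points from left to right, right spine, lower points from right to left. Passing to the limit, for lower points $x\le x'$ and upper points $y\le y'$ in left-to-right order,
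$$d(x,y)+d(x',y')\le d(x,y')+d(x',y).\tag{3}$$

Let $\varphi(i)=d(a_0,b_i)$. By (3) and translation invariance, $\varphi$ is convex. Crossing a copy costs at least $1$, so $\varphi(i)\ge|i|$, and $\varphi$ has a minimizer $i^*$ with $|i^*|\le\varphi(0)=O(\mu)$.

Fix stubs $x,y$ and let $\psi(i)=d(x_0,y_i)$. Suppose that $x$ is lower and $y$ is upper, so that $a_0\le x_0\le a_1$ and $b_i\le y_i\le b_{i+1}$. Applying (3) twice in each line gives
$$\psi(i)-\psi(i-1)\ge d(a_1,y_i)-d(a_1,y_{i-1})=d(a_1,y_i)-d(a_2,y_i)\ge\varphi(i-1)-\varphi(i-2),$$
$$\psi(i)-\psi(i-1)\le d(a_0,y_i)-d(a_0,y_{i-1})=d(a_0,y_i)-d(a_1,y_i)\le\varphi(i+1)-\varphi(i).$$
Hence $\psi$ attains its minimum in $[i^*-1,i^*+1]$.

Suppose instead that $x$ and $y$ are on the same side. For $i\ge2$, the points $x_0,x_1,y_i,y_{i+1}$ appear in this order, so circularity gives $2\psi(i)\ge\psi(i+1)+\psi(i-1)$. A non-negative concave sequence is non-decreasing, so $\psi(i)\ge\psi(1)$ for $i\ge1$. Symmetrically, $\psi(i)\ge\psi(-1)$ for $i\le-1$.

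We therefore output $d$ on the stubs of copies $-1,0,1,i^*-1,i^*,i^*+1$. All distances that we need are $O(\mu^2)$, so the copies with $|i|=O(\mu^2)$ determine them. A finite strip restricted to its two extreme spines and to the upper and lower points of $O(1)$ copies has width $O(\mu)$, because all but $O(1)$ of its gaps come from $O(1)$ copies of $S$. Repeated doubling builds such a strip with $\tilde O(1)$ applications of Theorem 1.2. This lets us evaluate $\varphi$, find $i^*$ by binary search, and build the output. ∎

## B Short Paths: Formal Proofs

In this section, $P$ is a plane graph with stubs, of initial size $m=O(n)$. It has at most $\kappa$ stubs at any time and undergoes $U$ operations. An operation inserts or deletes an edge or a stub, or it requests an emulator. The operations do not depend on our random choices. We are also given a length bound $R\ge 1$, and we assume $\kappa,U,R=\hat O(\sqrt n)$.

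We start with a truncated version of the construction in [AKPW95].

**Lemma B.1.** *There is $\alpha=2^{O(\sqrt{\log n}\log\log n)}$ with the following property. Given a graph of size $M=O(n)$ with edge lengths $\ell\ge1$, and given $1\le\Lambda\le n^{O(1)}$, one can sample in $\tilde O(M)$ time a subforest $F$ with trees of diameter at most $\alpha\Lambda$ such that every edge $xy$ satisfies $\mathbb E[\min\{\Lambda,\operatorname{dist}_F(x,y)\}]\le\alpha\ell(xy)$.*

*Proof.* Let $p=2^{-\lceil\sqrt{\log n}\rceil}$, let $\rho=\Theta(p^{-1}\log n)$ be the depth bound of Fact 2.5, and let $\sigma=4\rho+1$. We run rounds $i=0,\dots,I$, where $I=\lceil\log_\sigma\Lambda\rceil=O(\sqrt{\log n})$. Round $i$ contracts the current trees, applies Fact 2.5 to the edges of length at most $\sigma^i$, and adds the sampled edges to $F$. By induction, the diameters after round $i$ are at most $(2\rho+1)\sigma^i+2\rho\sigma^i=\sigma^{i+1}$.

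The claim is trivial for edges of length at least $\Lambda$. For an edge of length $\ell<\Lambda$, let $i=\lceil\log_\sigma\ell\rceil$. Its endpoints are still separated before round $i+j$ with probability at most $p^j$. The expectation is thus at most
$$\sum_{j=0}^{I+1}p^j\sigma^{i+j+1}\le\ell\,\sigma^2\cdot O(\log n)^{I+2}.\qquad ∎$$

Let $\tau=2^{\lceil\log^{3/4}n\rceil}$. For a time $t>0$, let $t^-$ be $t$ with its lowest non-zero base-$\tau$ digit set to zero. We derive the state after $t$ operations from the state after $t^-$ operations. The chain $t,t^-,\dots,0$ has at most $L=O(\log^{1/4}n)$ steps, and $t^-$ belongs to the chain of $t-1$. Moreover, $\sum_{t\le U}(t-t^-)=O(U\tau L)$. An edge is *new* at time $t$ if it was inserted after $t^-$.

**Lemma B.2.** *In total time $\tilde O(m+U^2\tau)$, one can maintain frames with forests $F_t$ such that:*

1. *all trees have diameter at most $D=\hat O(R)$;*
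2. *each edge present at time $t$ is live with probability at least $1-\frac1{2R}$;*
3. *$F_t$ differs from $F_{t^-}$ in $O(t-t^-)$ edges, which are reported;*
4. *an edge outside $F_t$ is live exactly when it is new or was live at time $t^-$, and its endpoints lie in one tree of $F_t$.*

*Proof.* Let $\Lambda=2R(11\alpha)^{L+1}$. We sample $F_0$ by Lemma B.1 and declare all edges within its trees live. For $t>0$, property 4 defines the live edges implicitly.

*Construction.* Take the minimal subforest of $F_{t^-}$ that connects, within each tree, the vertices touched by updates since $t^-$. Let $B$ consist of these vertices and the branching vertices of the subforest. The subforest splits into $O(t-t^-)$ paths with ends in $B$ and interiors disjoint from $B$. Remove a uniformly random edge of each path from $F_{t^-}$. A deleted forest edge forms a path by itself, so it is removed.

Each remaining tree either is an untouched old tree or contains exactly one vertex of $B$. For a vertex $x$ in a tree of the latter kind, let $r(x)$ be that vertex of $B$, and let $d(x)$ be the tree distance from $x$ to $r(x)$.

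Form a graph on $B$ as follows. Each current edge $xy$ for which $r(x)$ and $r(y)$ are defined and distinct gives an edge $r(x)r(y)$ of length $\ell(xy)=d(x)+1+d(y)$. Among parallel edges, keep a shortest one. Apply Lemma B.1 to this graph, and add the edges of $P$ corresponding to the sampled forest. The result is $F_t$.

Property 3 is immediate. The diameter bound at most doubles and then grows by $\alpha\Lambda$. Hence $D=2^{L+1}\alpha\Lambda=\hat O(R)$ suffices for property 1.

*Probability.* Let $c_t(xy)=\min\{\Lambda,\operatorname{dist}_{F_t}(x,y)\}$ if $xy$ is live, and $c_t(xy)=\Lambda$ otherwise. A new edge has both endpoints in $B$, so $\mathbb E[c_t(xy)]\le\alpha$.

For any other edge, we condition on the state at time $t^-$ and show $\mathbb E[c_t(xy)]\le11\alpha\,c_{t^-}(xy)$. We may assume that $c_{t^-}(xy)<\Lambda$ and that the tree containing $x$ and $y$ is touched. Let $\pi$ be the tree path between them. If $r(x)=r(y)$, then $\pi$ survives.

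If $r(x)\ne r(y)$, then $\pi$ contains a removed edge, so it passes through the vertex $\hat x$ of the subforest nearest to $x$. If $\hat x\in B$, then $d(x)\le|\pi|$. Otherwise, $\hat x$ is interior to one of the paths, say $J$, and there are two cases.

- The removed edge of $J$ is not on $\pi$. Then $\pi$ follows $J$ to $r(x)$, so $d(x)\le|\pi|$.
- The removed edge of $J$ is on $\pi$. This has probability at most $|\pi|/|J|$, and then $d(x)\le|\pi|+|J|$.

The same holds for $y$. Therefore $\mathbb E[\mathbf 1_{r(x)\ne r(y)}\,\ell(xy)]\le5|\pi|$, and
$$\mathbb E[c_t(xy)]\le|\pi|+(1+\alpha)\cdot5|\pi|\le11\alpha|\pi|.$$
By induction along the chain, $\mathbb E[c_t(xy)]\le(11\alpha)^{L+1}$. Markov's inequality gives property 2.

*Implementation.* Fix a centroid decomposition of $F_0$. We maintain a growing vertex set $Y$ that is closed under centroid ancestors. It receives every vertex just before an update touches it, every set $B$, and the endpoints of every edge removed from or added to a forest. Thus $|Y|=\tilde O(U\tau)$.

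Call the components of $F_0-Y$ *fragments*. Each fragment has $O(\log n)$ forest neighbors, all in $Y$, and all our forests agree on its incident edges. Using lowest common ancestors in $F_0$, we build in $\tilde O(|Y|)$ time the subforest of $F_{t^-}$ connecting $Y$, with degree-two vertices outside $Y$ suppressed. On it, we find $B$ and sample the removed edges by level-ancestor queries. After extending $Y$, we compute $r$ and $d$ on $Y$ in the same way.

It remains to find the shortest parallel edges. Let $N(x)=\{x\}$ for $x\in Y$. For other vertices, let $N(x)$ be the set of forest neighbors of the fragment of $x$. For distinct $a,b\in Y$, we keep a heap of the edges $xy$ with $a\in N(x)$ and $b\in N(y)$, keyed by $\operatorname{dist}_{F_0}(a,x)+1+\operatorname{dist}_{F_0}(y,b)$. Whenever $r(x)$ is defined, all $a\in N(x)$ have $r(a)=r(x)$, and
$$d(x)=\min_{a\in N(x)}\big(\operatorname{dist}_{F_0}(x,a)+d(a)\big).$$
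Hence the heap minima determine the graph on $B$.

There are only $O(|Y|\log^2n)$ non-empty heaps. Indeed, contract each fragment that has a forest neighbor into a random such neighbor. This gives a planar graph on $Y$ in which each pair with a non-empty heap is adjacent with probability $\Omega(\log^{-2}n)$.

The fragment of a vertex changes $O(\log n)$ times, so all heap updates take $\tilde O(m+U)$ time. The remaining work is $\tilde O(|Y|)$ per operation. ∎

We now maintain parse trees for these frames.

**Lemma B.3.** *In total time $\hat O(m+U\sqrt n)$, one can maintain, for every tour, a parse tree of depth $O(L\log n)$ with a table and a summary at each node. After time $0$, only $\hat O(U)$ parse trees are created.*

*Proof.* For a double block $(u,v)$, let $u^\circ$ and $v^\circ$ be the single blocks obtained by turning the rung brackets into blanks. Whenever we create a node for $(u,v)$, we also provide parse trees for $u^\circ$ and $v^\circ$. For an atom, these are two blanks. After an attachment or a nesting, each of them already exists or is a concatenation of two existing single blocks. This needs at most two extra nodes, whose heights do not exceed that of $(u,v)$.

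At time $0$, we apply Lemma A.4 to the atoms of each tour. By Lemma A.6, this takes $\tilde O(m)$ time.

For $t>0$, call a letter of time $t^-$ *dirty* if it is deleted, if its edge enters or leaves the forest, or if its successor changes. There are $O(t-t^-)$ dirty letters. Tours without dirty letters do not change. From the parse trees of the other tours, collect the maximal nodes without dirty letters. There are $\tilde O(t-t^-)$ of them, and their arcs are still arcs at time $t$.

By property 4 of Lemma B.2, the letters of a collected block keep their roles, with one exception. If the arcs of a double block $(u,v)$ now lie in different tours, then exactly its rungs cease to be live. We replace such a block by $u^\circ$ and $v^\circ$.

We create atoms for the $O(t-t^-)$ current letters not yet covered. Every changed tour contains one of these letters. Following successors, we arrange the arcs into tours and apply Lemma A.4 to each. This adds $O(\log n)$ to the depth and creates $\tilde O(t-t^-)$ nodes, each in $\tilde O(D+\kappa)$ time. Old nodes are shared, and their contents never change.

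To locate letters, we retain only the nodes created along the current chain of times, with pointers from letters to atoms and from children to parents. A letter belongs to $O(\log n)$ nodes created at any one time. Hence all nodes containing it, and in particular its most recent root, can be found in $\tilde O(1)$ time. Summing over $t$ completes the proof. ∎

For a connected plane graph $K$, let $h(K)$ be the number of its faces that contain stubs. The *excess* of $P$ is the sum of $\max\{0,h(K)-2\}$ over its components $K$.

**Lemma B.4.** *Suppose that the excess of $P$ is $O(\log n)$ at every request. In total time $\hat O(m+U\sqrt n)$, one can answer each request with a sound emulator of size $\hat O(\sqrt n)$ that, with high probability, preserves all distances of at most $R$ between stubs.*

*Proof.* We run $O(\log n)$ independent copies of Lemmas B.2 and B.3 and unite their outputs. In each copy, a fixed path of length at most $R$ is entirely live with probability at least $1/2$, and then it lies in a single graph $P_A$. It therefore suffices to preserve the distances in $P_A$ between its stubs, for each tree $A$ that has a stub.

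Let $h=h(P_A)$. Call a block *clean* if it hides no stub. A block that hides a stub contains all stubs of the same face, because they lie between the same brackets or the same rungs. Fix one stub per face. Every unclean node is then an ancestor of one of $h$ leaves. Hence the maximal clean nodes number $\tilde O(h)$, and they partition the tour. We find them by a search from the root. Each exposed stub shares its face with an end of its arc, so the order of these nodes' arcs reveals $h$ and the faces with stubs.

We output the tables of these nodes and of all their descendants that contain stubs, restricted to the stubs. We then distinguish three cases.

- If $h=1$, we open the tour between two arcs in the face with stubs. This gives a clean single block $Q$ with $\Gamma(Q)=P_A$. We build $Q$ from the maximal clean nodes by Lemma A.4 and output the new tables, restricted to stubs. Lemma A.6 gives correctness.
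- If $h=2$, we open the tour in both faces and get a clean double block $Q$. We proceed as before and also output the metric of Lemma A.7. This metric covers the shortest paths that meet the spine. The other shortest paths lie in $\Gamma(Q)$, where Lemma A.6 applies.
- If $h\ge3$, we output the whole summaries of the maximal clean nodes. By Observation A.2, a path passes between blocks only at spine vertices. A shortest path that meets a spine is thus covered by the summaries. Any other shortest path stays in one block, where Lemma A.6 applies.

Each stub appears $\tilde O(1)$ times, and the third case adds $\tilde O(hD)$ spine points. To bound these, consider a component $K$ containing $q\ge1$ trees of the third kind. Connect each such tree $A$ to the faces of $K$ in which it has a stub. This gives a simple bipartite planar graph in which $A$ has degree at least $h(P_A)$. By Euler's formula,
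$$3q\le\sum_Ah(P_A)\le2(q+h(K))-4,\qquad\text{so}\qquad\sum_Ah(P_A)\le6(h(K)-2).$$
The output therefore has size $\tilde O(\kappa+D)$, and listing it takes the same time.

The constructions for $h\le2$ are performed at most once per parse tree and then stored. They cost $\tilde O(m)$ in total for the initial parse trees and $\tilde O(D+\kappa)$ for each later one. ∎

## C Dynamic Distance Queries: Formal Proofs

We first remove the length bound. Let $P_0$ be a plane graph with $m$ vertices, where $\sqrt n/3\le m\le n$, and with $\eta=O(\log n)$ designated faces called *holes*. A graph $P$, initially $P_0$, undergoes $U=O(\sqrt n)$ operations. These are edge insertions, edge deletions, insertions of stubs called *ports*, and requests. Initially, there are $O(\sqrt n)$ ports. We require that each port, when created, lies in a face of the surviving part of $P_0$ that contains a hole. As before, the operations do not depend on our random choices.

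**Lemma C.1.** *In total time $\hat O(m+U\sqrt n)$, one can answer each request with an emulator of size $\hat O(\sqrt n)$ that is sound for $P$ and, with high probability, preserves all distances between ports.*

*Proof.* We partition the edges of $P$ into a subgraph $H$, initially $P_0$, and a set $Z$, initially empty. Inserted edges go to $Z$, so $H$ only loses edges. A *key vertex* is a vertex with a port or with an incident edge in $Z$. We also maintain the structure of Fact 2.6 on $P$. Let $\Delta=\lceil\sqrt n\rceil$ and $R=4\gamma\Delta$.

*Keeping key vertices close.* Upon a request, we pick a key vertex $z$ in every component of $H$ that has one. We estimate its distance to the other key vertices of that component. If the estimate for some $x$ exceeds $2\gamma\Delta$, then $\operatorname{dist}_H(x,z)>2\Delta$.

In that case, we grow breadth-first balls in $H$ around $x$ and $z$, scanning darts at the same rate. A search stops at the first radius where the number of leaving edges is at most $\varepsilon$ times the volume (the degree sum) of the ball. Until then, the volume grows by a factor of at least $1+\varepsilon$ per layer. For a suitable $\varepsilon=O(\Delta^{-1}\log n)$, both stopping radii are at most $\Delta$, so the two balls are disjoint. The ball that finishes first thus has at most half the volume of the component. We move its leaving edges to $Z$ and repeat the whole test.

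We charge the search and the moved edges to the darts of that ball. Each dart is charged $O(\log n)$ times overall. Hence all searches take $\tilde O(m)$ time, and only $U+\tilde O(m/\sqrt n)$ edges ever enter $Z$. In particular, there are $\tilde O(\sqrt n)$ key vertices, and one test takes $\hat O(\sqrt n)$ time. Every repetition moves an edge, so the tests fit within the claimed time. When the process ends,

$$\text{key vertices in one component of $H$ are at distance at most $R$ in $P$.}\tag{4}$$

*Active faces.* The incidence graph of the components and the faces of $H$ is a tree $\mathcal T$. Call a face *active* if it belongs to the minimal subtree connecting the faces that contain holes. Equivalently, an active face contains a hole or separates two holes on the sphere. This property is preserved when faces merge.

Each edge of $Z$ lies in a face of $H$. Let $X\subseteq Z$ consist of the edges in active faces. Then an edge leaves $X$ only when it is deleted from $P$.

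To compute $X$, we label each corner of $P_0$ with its component and its face in $H$. Removing an edge from $H$ merges two faces or, if both its sides lie in one face, splits a component. In both cases we relabel the smaller part, which gives $O(m\log m)$ label changes in total. We keep $\mathcal T$ in a link-cut tree, so that $O(\eta)$ path queries test whether a face is active. At each request, after establishing (4), we test the faces of all edges in $Z$.

Let $P'$ be $P$ with each edge of $X$ replaced by two stubs. Every stub of $P'$ is at a key vertex and lies in an active face.

**Claim C.2.** *In each component of $P'$, all stubs belong to one component of $H$. The excess of $P'$ is at most $\eta$.*

*Proof.* A path in $P'$ induces a walk in $\mathcal T$ that avoids active faces. Suppose that it connects distinct components $C,C'$ of $H$ that are incident to active faces $f,f'$, respectively. The tree path from $C$ to $C'$ contains a face, and all its faces are inactive. Extending it by $f$ and $f'$ gives a tree path between active faces through an inactive one. This is a contradiction.

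Now let $K$ be a component of $P'$ with its stubs on $C$. The faces of $C$, viewed on its own, correspond to the branches of $\mathcal T$ at $C$. The rest of $K$ never enters a branch that begins with an active face. Hence $h(K)$ is at most the number of active faces incident to $C$. If this number is at least three, it is the degree of $C$ in the minimal subtree. That subtree has at most $\eta$ leaves, so its degrees exceed two by at most $\eta$ in total. ◁

We run Lemma B.4 on $P'$. This graph has $\tilde O(\sqrt n)$ stubs and undergoes $\tilde O(U+m/\sqrt n)$ operations. These are a deterministic function of the operations on $P$. The total time is $\hat O(m+U\sqrt n)$.

We return the resulting emulator together with the edges of $X$, each as a two-point metric. It is sound for $P$. For exactness, split a shortest path of $P$ between two ports at the edges of $X$. Each part is a shortest path of $P$ that connects two stubs within $P'$. By Claim C.2 and (4), its length is at most $R$, so Lemma B.4 preserves it. ∎

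We are now ready to prove the main theorem.

*Proof of Theorem 1.1.* We work in phases of $\lceil\sqrt n\rceil$ operations and show that a phase takes $\hat O(n)$ time.

*Regions.* At the start of a phase, we decompose the graph recursively by Fact 2.4 until the *regions* have at most $\sqrt n$ vertices. Each child receives the vertices and edges on one side of the curve, together with the vertices on the curve. The depth is $O(\log n)$, and each region has at least $\sqrt n/3$ vertices. A split increases the vertex count by a factor of $1+O(n^{-1/4})$, so each level has total size $O(n)$.

For a region $P$ and a proper ancestor of $P$, the open opposite side of the ancestor's curve lies in one face of $P$. We declare this face a hole. Each vertex of $P$ that lies on an ancestor's curve gets a port in the corresponding hole. The curve sizes decrease geometrically, so there are $O(\sqrt n)$ ports. We run Lemma C.1 on every region except the root.

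*Updates.* A deletion is passed to the $O(\log n)$ regions containing the edge. An inserted edge $xy$ is passed down from the root, each time to one child that contains both endpoints.

If it gets stuck at an internal region, we store it there. In this case, $x$ and $y$ lie strictly on opposite sides of that region's curve. In every proper descendant where $x$ occurs without a port, we create a port at the position of the new dart. We do the same for $y$. These ports are valid, because the edge $xy$ crosses no surviving edge and leads to the opposite side of the curve, which lies in a hole. A vertex occurs without a port in at most one region per level, so $O(\log n)$ regions are affected.

This maintains the following invariant: a vertex of a region has a port there whenever it is incident to an edge outside that region.

*Queries.* Given $s$ and $t$, choose leaves containing them and consider the two root-to-leaf paths. We form one emulator from:

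- the edges of the two leaves;
- the edges stored at regions on the two paths;
- the emulators of Lemma C.1 for the $O(\log n)$ regions hanging off these paths.

Every edge of the graph is listed explicitly or belongs to one of the hanging regions. If $s$ or $t$ occurs in a hanging region, then it lies on an ancestor's curve and has a port there. By the invariant, a shortest path from $s$ to $t$ thus splits into listed edges and port-to-port paths within hanging regions. The combined emulator is sound, and it preserves $\operatorname{dist}(s,t)$ with high probability. Its size is $\hat O(\sqrt n)$, so Fact 2.3 answers the query in $\hat O(\sqrt n)$ time.

*Analysis.* The regions have total size $O(n\log n)$ and receive $O(\sqrt n\log n)$ operations per phase. By Lemma C.1, a phase takes $\hat O(n)$ time.

Finally, fix an adversary that sees the answers, and consider the sequence it generates when all answers are correct. This sequence does not depend on our random choices. By a union bound, we answer all of it correctly with high probability, and in that event it is the sequence that actually occurs. ∎
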